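\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\bms}{\mathrm{m}^{\mathrm{BMS}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
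\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hull}{Hull}
\DeclareMathOperator{\Ad}{Ad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Exponential Mixing Via Random Walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Khalil's theorem that the geodesic flow of a geometrically finite rank one locally symmetric space mixes exponentially fast for the Bowen--Margulis--Sullivan measure. The proof applies to all bounded Lipschitz observables. We first show that a Lipschitz multiple of the Patterson--Sullivan measure is stationary for a contracting random walk with an exponential moment, so that the flow is a factor of a suspension over a Bernoulli shift. Dolgopyat's estimate then follows from the independence of the steps and from the fact that a power of the visual metric is a kernel of finite rank. We use no Markov partition, anisotropic Banach space, doubling or non-concentration estimate, or additive combinatorics.
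\end{abstract}

\maketitle

\section{Introduction}

\subsection{Exponential mixing}
Let $\HH$ be a real, complex or quaternionic hyperbolic space, or the Cayley plane, and let $\G$ be a discrete, non-elementary, geometrically finite group of isometries of $\HH$. We write $g_t$ for the geodesic flow on $\Xcal=\G\backslash \mathrm{T}^1\HH$ and $\bms$ for the Bowen--Margulis--Sullivan measure, normalized to have mass one. For a function $f$ on $\Xcal$, let $\norm{f}_{\Lip}$ be the sum of $\sup|f|$ and the Lipschitz constant of the lift of $f$ to $\mathrm{T}^1\HH$ in the Sasaki metric.

\begin{thm}\label{thm:main}
There are constants $\sigma_0>0$ and $C\geq 1$, depending only on $\G$, such that for all bounded Lipschitz functions $f,g$ on $\Xcal$ and all $t\geq 0$,
\[
\Big|\int_\Xcal f\circ g_t\cdot g\,d\bms-\int_\Xcal f\,d\bms\int_\Xcal g\,d\bms\Big|
\leq Ce^{-\sigma_0t}\norm{f}_{\Lip}\norm{g}_{\Lip}.
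\]
\end{thm}

For $f\in C_c^3(\Xcal)$ and $g\in C_c^2(\Xcal)$, with a constant that also depends on the support of $g$, this is the main theorem of Khalil~\cite[Theorem 1.1]{Khalil}. Our purpose is to give a short proof of it. The group may have torsion and need not be Zariski dense. Beyond standard tools from analysis and Lie theory, we use only the classical facts listed in Section~\ref{sec:prelims}.

\begin{remark}
Theorem~\ref{thm:main} also yields the resonance expansion~\cite[Theorem 1.2]{Khalil} as it is stated there, with $\sigma=\sigma_0$ and an empty list of resonances. We do not address the other results of that article, such as the uniformity of $\sigma$ in finite covers, the meromorphic continuation to an explicit half plane, or the flattening theorems.
\end{remark}

\subsection{Stationarity of Patterson--Sullivan measures}
The following result takes the place of a symbolic coding. Let $\La$ be the limit set and $\mu$ the Patterson--Sullivan measure seen from a basepoint $o$. Write $|\g|=\dist(o,\g o)$, and let $|\g'|$ be the conformal derivative of $\g$ on the boundary.

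\begin{thm}\label{thm:stationary}
Let $U^+,U^-$ be disjoint compact subsets of $\La$ with non-empty interior in $\La$. Let $\nu$ be a probability measure supported in $U^+$ whose density with respect to $\mu$ is Lipschitz on $\La$. Then there are a probability measure $p$ on $\G$ and $\e_0\in(0,1]$ such that
\[
\nu=\sum_{\g\in\G}p_\g\,\g_*\nu,\qquad \sum_{\g\in\G}p_\g e^{\e_0|\g|}<\infty .
\]
Moreover, every $\g\in\supp p$ satisfies $\g U^+\subseteq U^+$ and $\g^{-1}U^-\subseteq U^-$, with $|\g'|\leq 1/2$ on $U^+$ and $|(\g^{-1})'|\leq 1/2$ on $U^-$.
\end{thm}

The sets $\g U^+$ are allowed to overlap. In exchange, the weights $p_\g$ are constants rather than functions. Both features shorten the proof.

\subsection{Prior results}
For convex cocompact groups, exponential mixing was obtained by Naud~\cite{Naud} and Stoyanov~\cite{Stoyanov} using Dolgopyat's method~\cite{Dolgopyat}; see~\cite{ChowSarkar} for frame flows. For real hyperbolic manifolds with large critical exponent it follows from representation theory~\cite{MohammadiOh,EdwardsOh}. Li and Pan~\cite{LiPan} treated all geometrically finite real hyperbolic manifolds with cusps by constructing a countable Markov coding, a construction recently carried to higher rank by Kim, Oh and Pan~\cite{KimOhPan}. To our knowledge, the only previous proof for all $\HH$ is Khalil's. It combines Margulis functions, anisotropic Banach spaces, and a flattening theorem based on the Balog--Szemer\'edi--Gowers lemma and Hochman's inverse theorem.

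Connell and Muchnik~\cite{ConnellMuchnik} realized Patterson--Sullivan measures as stationary measures by successively subtracting translates. Li obtained an exponential moment for convex cocompact real hyperbolic groups in the appendix to~\cite{LiNaudPan}. The arXiv version of that appendix remarks that such a moment is impossible in the presence of cusps. The obstruction known to us~\cite{GuivarchLeJan} concerns word length, and does not apply to $|\g|$, which grows only logarithmically in the word length on parabolic subgroups. Dolgopyat estimates for random walks and for overlapping self-conformal measures were proved in other settings in~\cite{Li,AlgomHertzWang,BakerSahlsten}.

\subsection{Outline of the argument}
Section~\ref{sec:stationary} proves Theorem~\ref{thm:stationary} and is the only step that deals with the cusps. We subtract a small multiple of a translate of $\nu$ from a Lipschitz density, cut what remains along shadows, pull each piece back to unit size, and repeat. This is a coupling argument in the spirit of Young~\cite{Young}, and the norm that it contracts is modelled on the proof of Harris' theorem by Hairer and Mattingly~\cite{HairerMattingly}.

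Section~\ref{sec:temporal} establishes non-integrability. We measure the distance between two points by the largest cross-ratio they form with the backward limit set of the walk. This is a Hilbert projective pseudo-metric, as in~\cite{Birkhoff}. Equivalence of norms on a finite dimensional space gives everything we need about it, on all cylinders at once. As a result, neither the Zariski closure of $\G$ nor the two expansion rates of a non-real hyperbolic space play any role.

Section~\ref{sec:dolgopyat} proves a Dolgopyat estimate. The local norms and the use of strict convexity there follow Dyatlov and Jin~\cite{DyatlovJin}. The gains from different steps are collected by a martingale and a Chernoff bound. The idea of using large deviations at this point appears in~\cite{TsujiiZhang,LiPanSarkar}.

Section~\ref{sec:proof} presents the geodesic flow as a factor of a suspension, in the coordinates used in~\cite{LiPan}. It then deduces Theorem~\ref{thm:main} by the usual Laplace transform argument; cf.~\cite{Pollicott,Dolgopyat,AGY}.

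\section{Preliminaries}\label{sec:prelims}

\subsection{The visual metric}
We scale the metric of $\HH$ so that the largest sectional curvature is $-1$. All curvatures then lie in $[-4,-1]$. We choose the basepoint $o$ in the closed convex hull $\Hull(\La)$. The Gromov product $(x|y)$ based at $o$ extends continuously to $\HH\cup\partial\HH$, and
\[
d(x,y):=e^{-(x|y)}\leq 1
\]
satisfies the triangle inequality on all of $\HH\cup\partial\HH$~\cite[Theorems 4.2 and 5.1]{NicaSpakula}. On $\partial\HH$ it is the visual metric. Unless we say otherwise, balls, diameters and Lipschitz constants in $\partial\HH$ refer to $d$.

Let $\beta_x(z,z')=\lim_{z''\to x}(\dist(z,z'')-\dist(z',z''))$ be the Busemann function. For an isometry $\g$ and $x\in\partial\HH$, put $|\g'(x)|=e^{-\beta_x(\g^{-1}o,o)}$. This quantity obeys the chain rule and lies between $e^{-|\g|}$ and $e^{|\g|}$. Expanding the Gromov products gives, for $x,y\in\partial\HH$,
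\begin{gather}
d(\g x,\g y)^2=|\g'(x)|\,|\g'(y)|\,d(x,y)^2,\label{eq:conformal}\\
|\g'(x)|=e^{-|\g|}d(x,\g^{-1}o)^{-2},\qquad d(\g x,\g o)\,d(x,\g^{-1}o)=e^{-|\g|}.\label{eq:derivative}
\end{gather}

\subsection{Geometrically finite groups}
Let $\delta$ be the critical exponent of $\G$, that is, the abscissa of convergence of $\sum_\g e^{-s|\g|}$. We use the following classical facts. See~\cite{Bowditch} for the first two and~\cite{Sullivan,CorletteIozzi,DOP,Roblin} for the last two.
\begin{enumerate}
\item[(G1)] The set $\La$ is perfect, every $\G$-orbit in $\La$ is dense, and the repelling fixed points of loxodromic elements are dense in $\La$. Two loxodromic elements of $\G$ that share one fixed point share both.
\item[(G2)] There is a $\G$-invariant family of pairwise disjoint open horoballs, centered at the parabolic fixed points, such that $\G$ acts cocompactly on the complement of their union in $\Hull(\La)$. The family is empty if $\G$ is convex cocompact.
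\item[(G3)] The stabilizer in $\G$ of a parabolic fixed point has critical exponent strictly less than $\delta$.
\item[(G4)] The probability measure $\mu$ has support $\La$, has no atoms, and satisfies $\mu(\g E)=\int_E|\g'|^\delta\,d\mu$ for $\g\in\G$. The measure $\bms$ is finite and ergodic. In Hopf coordinates, its lift to $\mathrm{T}^1\HH$ is equivalent to the product of $\mu\otimes\mu$ with Lebesgue measure.
\end{enumerate}

\subsection{Notational convention}
We write $A\ll B$ if $|A|\leq CB$, and $A\asymp B$ if $A\ll B\ll A$. The constant $C$ may depend on $\G$ and on objects that have been fixed, such as $U^\pm$, $\nu$ and $p$. We write $\norm{h}_1$ for the norm in $L^1(\mu)$.

\section{Decomposing the Patterson--Sullivan Measure}\label{sec:stationary}

We deduce Theorem~\ref{thm:stationary} from the following statement.

\begin{prop}\label{prop:decompose}
Let $\nu=\varrho\mu$ be a probability measure with $\varrho$ Lipschitz. Let $V\subset\La$ have non-empty interior and be disjoint from $\supp\varrho$. For every Lipschitz function $h\geq0$ on $\La$ there are weights $p_\g\geq0$ and $\eta>0$ such that
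\[
h\mu=\sum_{\g\in\G}p_\g\,\g_*\nu,\qquad \sum_{\g\in\G}p_\g e^{\eta|\g|}<\infty,
\]
and $\g(\La\setminus V)\subseteq\supp h$ whenever $p_\g>0$.
\end{prop}

\subsection{Cutting along shadows}

\begin{lem}\label{lem:cover}
There is $R\geq1$ with the following property. For every $L>0$ there are a set $I\subseteq\{\g\in\G:|\g|\geq L\}$ and $\eta_0>0$ such that $\sum_{\g\in I}e^{-(\delta-\eta_0)|\g|}<\infty$, and $\mu$-almost every $x$ satisfies $d(x,\g o)\leq Re^{-|\g|}$ for some $\g\in I$.
\end{lem}

\begin{proof}
By (G2), there is $R_0$ such that every point of $\Hull(\La)$ outside the horoballs is within $R_0$ of $\G o$. Since the horoballs are disjoint, volume comparison shows that a bounded set meets only finitely many of them. Let $H_1,\dots,H_k$ be those meeting the closed ball $B$ of radius $L+R_0$ about $o$. Let $I$ consist of the $\g$ with $|\g|\geq L$ for which $\g o$ is within $R_0$ of $B\cup\partial H_1\cup\dots\cup\partial H_k$.

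If $\g o$ is within $R_0$ of $\partial H_i$, there are only finitely many possibilities for $\g^{-1}H_i$. So $I$ is covered by a finite set and finitely many cosets of the stabilizers of the $H_i$, and (G3) provides $\eta_0$.

Let $x\in\La$ be any point that is not parabolic; this excludes only a countable, hence null, set. The ray from $o$ to $x$ lies in $\Hull(\La)$. Where it crosses $\partial B$, it is either outside all the horoballs or inside some $H_i$, which it later leaves. In both cases it contains a point $z\in\partial B\cup\bigcup_i\partial H_i$ outside all the horoballs with $\dist(o,z)\geq L+R_0$. Choose $\g$ with $\dist(z,\g o)\leq R_0$. Then $\g\in I$ and $(x|\g o)\geq (x|z)-R_0\geq|\g|-2R_0$. Take $R=e^{2R_0}$.
\end{proof}

\begin{lem}\label{lem:split}
There are $I\subseteq\G$, $\eta_0>0$ and $C_0\geq1$ such that for every Lipschitz $h\geq0$ on $\La$ we can write $h\mu=\sum_{\g\in I}\g_*(h_\g\mu)$, where $h_\g\geq0$, $\g(\supp h_\g)\subseteq\supp h$, and
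\begin{equation}\label{eq:split}
\sum_{\g\in I}\Lip h_\g\leq\tfrac14\Lip h+C_0\norm{h}_1,\qquad
\sum_{\g\in I}e^{\eta_0|\g|}\big(\norm{h_\g}_1+\Lip h_\g\big)\ll\norm{h}_1+\Lip h .
\end{equation}
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:cover} with a large $L$, and list $I=\{\g_1,\g_2,\dots\}$ in order of non-decreasing $|\g_i|$. Put
\[
\psi_i(x)=\min\big\{1,\big(2-R^{-1}e^{|\g_i|}d(x,\g_io)\big)_+\big\},\qquad
\chi_{\g_i}=\max_{l\leq i}\psi_l-\max_{l<i}\psi_l,
\]
an empty maximum being $0$. Then $0\leq\chi_{\g_i}\leq\psi_i$, $\Lip\chi_\g\leq2e^{|\g|}$, and $\sum_\g\chi_\g=1$ almost everywhere. By (G4), the functions
\[
h_\g=|\g'|^\delta\cdot(h\chi_\g)\circ\g
\]
decompose $h\mu$ as required.

By~\eqref{eq:derivative}, $h_\g(x)=0$ unless $d(x,\g^{-1}o)\geq1/(2R)$. Consider the larger set where $d(x,\g^{-1}o)\geq1/(4R)$. There, \eqref{eq:conformal} and~\eqref{eq:derivative} show that $\g$ has Lipschitz constant $\ll e^{-|\g|}$, and that $|\g'|^\delta$ has supremum and Lipschitz constant $\ll e^{-\delta|\g|}$. The complement of this set is at distance at least $1/(4R)$ from $\supp h_\g$. Hence, on all of $\La$ and with constants independent of $L$,
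\[
\sup h_\g\ll e^{-\delta|\g|}\sup h,\qquad \Lip h_\g\ll e^{-\delta|\g|}\big(e^{-|\g|}\Lip h+\sup h\big).
\]
This gives the second bound in~\eqref{eq:split}, because $\sup h\leq\norm{h}_1+\Lip h$.

Since $\sum_{\g\in\G}e^{-(\delta+1)|\g|}$ converges, we can fix $L$ so that $\sum_\g\Lip h_\g\leq\frac18\Lip h+C'\sup h$ for some constant $C'$. For every $r>0$ we have
\[
\sup h\leq r\Lip h+\norm{h}_1\Big/\inf_{x\in\La}\mu(B(x,r)),
\]
and the infimum is positive because $\La$ is compact and $\supp\mu=\La$. Taking $r=1/(8C')$ gives the first bound.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:decompose}}
Let $M=4(C_0+1)$. There is a finite set $\Acal\subset\G$ such that every ball of radius $1/(2M)$ in $\La$ contains $a(\La\setminus V)$ for some $a\in\Acal$. Indeed, the powers of a loxodromic element whose repelling point is interior to $V$ shrink $\La\setminus V$ to a point. By (G1) this point can be moved into any ball, and by compactness finitely many balls suffice.

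The density $\varrho_a$ of $a_*\nu$ with respect to $\mu$ is Lipschitz and vanishes outside $a(\La\setminus V)$. Fix $c\in(0,1/2]$ such that $c\sup\varrho_a\leq1/2$ and $c\Lip\varrho_a\leq1$ for all $a\in\Acal$, and set
\[
\norm{h}_*=\norm{h}_1+\frac{2c}{M}\Lip h .
\]

Given $h\geq0$, let $q=c\,(\norm{h}_1-M^{-1}\Lip h)_+$. If $q>0$, then $h\geq\norm{h}_1/2$ on the ball of radius $1/(2M)$ about a maximum point of $h$, and we choose $a\in\Acal$ with $a(\La\setminus V)$ inside that ball. If $q=0$, we choose $a$ arbitrarily. In both cases $\tilde h=h-q\varrho_a$ satisfies $0\leq\tilde h\leq h$ and
\[
\norm{\tilde h}_1\leq(1-c)\norm{h}_1+\frac cM\Lip h,\qquad \Lip\tilde h\leq\Lip h+\norm{h}_1 .
\]
Applying Lemma~\ref{lem:split} to $\tilde h$ gives
\begin{equation}\label{eq:round}
h\mu=q\,a_*\nu+\sum_{\g\in I}\g_*(\tilde h_\g\mu),
\end{equation}
with $\sum_\g\norm{\tilde h_\g}_1=\norm{\tilde h}_1$ and $\sum_\g\Lip\tilde h_\g\leq\frac14\Lip h+\frac M4\norm{h}_1$. Therefore
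\[
\sum_{\g\in I}\norm{\tilde h_\g}_*\leq\Big(1-\frac c2\Big)\norm{h}_1+\frac34\cdot\frac{2c}M\Lip h\leq\Big(1-\frac c2\Big)\norm{h}_* .
\]
We also have $\sum_\g e^{\eta_0|\g|}\norm{\tilde h_\g}_*\ll\norm{h}_*$ by~\eqref{eq:split}. H\"older's inequality now gives $\eta>0$, independent of $h$, such that
\[
\sum_{\g\in I}e^{\eta|\g|}\norm{\tilde h_\g}_*\leq(1-c/4)\norm{h}_* .
\]

Apply~\eqref{eq:round} to each $\tilde h_\g$, and continue. After $n$ rounds, the remainder has the form $\sum_{w\in I^n}w_*(h_w\mu)$, where we identify a sequence $w$ with its product, and
\[
w(\supp h_w)\subseteq\supp h,\qquad \sum_{w\in I^n}e^{\eta|w|}\norm{h_w}_*\leq(1-c/4)^n\norm{h}_* .
\]
In particular, the mass of the remainder tends to $0$. So $h\mu$ is the sum of the terms $q_w(wa_w)_*\nu$ removed along the way. Here $q_w\leq\norm{h_w}_*$ and $a_w\in\Acal$, which gives the exponential moment. If $q_w>0$, then $wa_w(\La\setminus V)\subseteq w(\supp h_w)\subseteq\supp h$. \qed

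\subsection{Proof of Theorem~\ref{thm:stationary}}
Let $\G^+$ be the semigroup of all $\g\in\G$ with $\g U^+\subseteq U^+$ and $\g^{-1}U^-\subseteq U^-$. We claim that, uniformly in $\g\in\G^+$,
\begin{equation}\label{eq:distortion}
|\g'(x)|\asymp|(\g^{-1})'(y)|\asymp e^{-|\g|}\qquad(x\in U^+,\ y\in U^-).
\end{equation}
By~\eqref{eq:conformal}, $|\g'(x)|/|(\g^{-1})'(y)|=d(\g x,y)^2/d(x,\g^{-1}y)^2\asymp1$. Hence $|\g'|$ is constant on $U^+$ up to a bounded factor. Of any two fixed distinct points of $U^+$, one is at distance $\gg1$ from $\g^{-1}o$, and at that point $|\g'|\asymp e^{-|\g|}$ by~\eqref{eq:derivative}. This proves the claim.

Write the density of $\nu$ as a finite sum of non-negative Lipschitz functions whose supports have diameter at most $\e$. Apply Proposition~\ref{prop:decompose} to each of them, with $V=U^-$, and add the results. We get $\nu=\sum_\g p_\g\g_*\nu$ with an exponential moment, and $\sum_\g p_\g=1$ by comparing masses.

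Every $\g\in\supp p$ maps $\La\setminus U^-$ into a subset of $U^+$ of diameter at most $\e$. It follows that $\g\in\G^+$, and that $e^{-|\g|}\ll\e$ by~\eqref{eq:conformal} and~\eqref{eq:distortion}. For small $\e$, \eqref{eq:distortion} gives the bounds on the derivatives. \qed

\section{The Temporal Function}\label{sec:temporal}

In this section we attach a cocycle to the random walk and show that it is non-integrable on every cylinder.

Fix $U^\pm$, $\nu$, $p$ and $\e_0$ as in Theorem~\ref{thm:stationary}. A \emph{letter} is an element of $\supp p$. A \emph{word} is a finite sequence of letters, acting through its product, and $e$ is the empty word. Let $\w=(\g_i)_{i\in\Z}$ be a sequence of independent letters with law $p$, and let $T$ be the shift $(T\w)_i=\g_{i+1}$. By contraction, the limits
\[
x(\w)=\lim_{n\to\infty}\g_1\g_2\cdots\g_nz^+,\qquad y(\w)=\lim_{n\to\infty}\g_0^{-1}\g_{-1}^{-1}\cdots\g_{-n}^{-1}z^-
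\]
exist and do not depend on $z^\pm\in U^\pm$. Taking $z^+$ independent of $\w$ with law $\nu$ shows that $x(\w)$ has law $\nu$. Let $K^+\subseteq U^+$ and $K^-\subseteq U^-$ be the closures of the ranges of $x(\cdot)$ and $y(\cdot)$. They are the closures of $\bigcup_\g\g K^+$ and $\bigcup_\g\g^{-1}K^-$ respectively, where $\g$ runs over the letters.

Each letter is loxodromic, with attracting point in $K^+$ and repelling point in $K^-$. The set $K^+$ is infinite because $\nu$ has no atoms. The set $K^-$ has at least two points: otherwise, by (G1), all letters would have the same attracting point, and $K^+$ would be that point.

For $x,x'\in K^+$ and $y,y'\in K^-$, define
\[
[x,x';y,y']=2\log\frac{d(x,y)\,d(x',y')}{d(x,y')\,d(x',y)} .
\]
This is additive in each pair; for instance $[x,x';y,y']+[x,x';y',y'']=[x,x';y,y'']$. By~\eqref{eq:conformal}, $[wx,wx';y,y']=[x,x';w^{-1}y,w^{-1}y']$ for every word $w$. Put
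\[
D(x,x')=\max_{y,y'\in K^-}\big|[x,x';y,y']\big|,\qquad D^-(y,y')=\max_{x,x'\in K^+}\big|[x,x';y,y']\big| .
\]
These are pseudo-metrics on $K^+$ and $K^-$, and both are $\ll d$. The size of a word is
\[
\ell(w):=\diam_D(wK^+)=\diam_{D^-}(w^{-1}K^-).
\]
Finally, fix $y_0\in K^-$, and for a word $w$ and $x\in K^+$ set
\[
\tau(w,x)=-\log|w'(x)|+2\log d(wx,y_0)-2\log d(x,y_0).
\]
Then $\tau(vw,x)=\tau(v,wx)+\tau(w,x)$. By~\eqref{eq:conformal} applied to $x$ and $w^{-1}y_0$, the function $\tau(w,x)$ differs from $2\log(d(x,w^{-1}y_0)/d(x,y_0))$ by a quantity independent of $x$. Hence
\begin{equation}\label{eq:temporal}
\tau(w,x)-\tau(w,x')=[x,x';w^{-1}y_0,y_0],\qquad\text{so that}\qquad|\tau(w,x)-\tau(w,x')|\leq D(x,x').
\end{equation}

Replacing $p$ by a convolution power preserves the conclusions of Theorem~\ref{thm:stationary} and does not change $K^\pm$.

\begin{prop}\label{prop:uni}
Let $\theta=1/100$. After replacing $p$ by a convolution power, there are a constant $C_2\geq2$ and a finite set $\Fcal$ of letters such that the following hold for all letters $\g$, words $w$, and $x,x'\in K^+$.
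\begin{enumerate}
\item We have $|\g|\geq1$, $\ 1\leq\tau(\g,x)\leq2|\g|$, and $D(\g x,\g x')\leq\theta D(x,x')$.
\item We have $\ell(e)>0$, $\ \ell(\g w)\leq\theta\ell(w)$, and $\ell(w\g)\geq e^{-C_2|\g|}\ell(w)$.
\item There are $a_1,a_2,c_1,c_2\in\Fcal$, depending on $w$, such that for all $x_1\in wa_1K^+$ and $x_2\in wa_2K^+$,
\[
\tfrac12\ell(w)\leq\big|\tau(c_1,x_1)-\tau(c_1,x_2)-\tau(c_2,x_1)+\tau(c_2,x_2)\big|\leq\ell(w).
\]
\end{enumerate}
\end{prop}

\subsection{A kernel of finite rank}
The following well-known fact is the essential use we make of the symmetry of $\HH$.

\begin{lem}\label{lem:rank}
There is $\kappa\geq1$ such that the functions $d(x,\cdot)^\kappa$, $x\in\partial\HH$, span a finite dimensional space $\Ecal$.
\end{lem}

\begin{proof}
Let $G$ be the identity component of the isometry group, and give its Lie algebra $\mathfrak g$ a Euclidean norm invariant under the stabilizer of $o$. For $x\in\partial\HH$, let $\mathfrak n_x\subset\mathfrak g$ be the Lie algebra of the horospherical group fixing $x$. Put $k=\dim\mathfrak n_x$, and let $v_x\in\bigwedge^k\mathfrak g$ be a unit vector spanning $\bigwedge^k\mathfrak n_x$. The Iwasawa decomposition gives
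\[
\Ad(\g)v_x=\pm|\g'(x)|^{-Q}v_{\g x}\qquad(\g\in G),
\]
where $e^{Qt}$, $Q\geq1$, is the determinant on $\mathfrak n_x$ of a translation by $t$ towards $x$.

Let $B$ be the invariant bilinear form on $\bigwedge^k\mathfrak g$ induced by the Killing form. By~\eqref{eq:conformal}, the ratio $B(v_x,v_y)^2/d(x,y)^{4Q}$ is $G$-invariant. It is therefore constant, since $G$ is transitive on pairs of distinct boundary points. The constant is not zero, because the Killing form pairs $\mathfrak n_x$ and $\mathfrak n_y$ non-degenerately when $x\neq y$. Numerator and denominator both vanish when $x=y$. So $d(x,y)^{4Q}$ is a quadratic polynomial in $v_y$, and we take $\kappa=4Q$.
\end{proof}

\begin{lem}\label{lem:norms}
The pseudo-metric $D$ is not identically zero. There is $C_1\geq1$, depending only on $K^\pm$, such that for all words $w$, all $x,x'\in K^+$ and all $y,y'\in K^-$,
\begin{align}
|[x,x';y,y']|&\leq C_1D(x,x')\,d(y,y'),& D(wx,wx')&\geq C_1^{-1}e^{-\kappa|w|}D(x,x'),\label{eq:plus}\\
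|[x,x';y,y']|&\leq C_1D^-(y,y')\,d(x,x'),& D^-(w^{-1}y,w^{-1}y')&\geq C_1^{-1}e^{-\kappa|w|}D^-(y,y').\label{eq:minus}
\end{align}
\end{lem}

\begin{proof}
We prove~\eqref{eq:plus}. Exchanging $K^+$ with $K^-$ and words with their inverses gives~\eqref{eq:minus}.

Write $\norm{u}_Y=\sup_Y|u|$. By~\eqref{eq:conformal}, $\G$ acts linearly on $\Ecal$ by $\g\cdot u=|(\g^{-1})'|^{-\kappa/2}\,u\circ\g^{-1}$, and $\g$ has operator norm at most $e^{\kappa|\g|/2}$ for $\norm{\cdot}_{\partial\HH}$. Let $\Ecal_0$ be the subspace of functions vanishing on $K^-$. A word $w$ maps $\Ecal_0$ into itself, hence onto itself, so $w^{-1}$ acts on $\Ecal/\Ecal_0$. On this finite dimensional space, $\norm{\cdot}_{K^-}$ is a norm. It dominates every seminorm and is equivalent to the quotient norm. Thus, for all $u\in\Ecal$,
\begin{equation}\label{eq:equivalence}
\Lip(u|_{K^-})\ll\norm{u}_{K^-},\qquad
\norm{u}_{K^-}\ll e^{\kappa|w|/2}\norm{w\cdot u}_{K^-}\leq e^{\kappa|w|}\norm{u}_{w^{-1}K^-}.
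\end{equation}

Given $x,x'\in K^+$ and $y'\in K^-$, consider the element of $\Ecal$ defined by
\[
u(y)=\frac{d(x,y)^\kappa}{d(x,y')^\kappa}-\frac{d(x',y)^\kappa}{d(x',y')^\kappa}.
\]
For $y\in K^-$ it equals $(d(x',y)/d(x',y'))^\kappa\big(e^{\kappa[x,x';y,y']/2}-1\big)$. Since $K^+$ and $K^-$ are disjoint compact sets, we get $|u(y)|\asymp|[x,x';y,y']|$ on $K^-$. By additivity, $\norm{u}_{K^-}\asymp D(x,x')$. As $u(y')=0$, the first bound in~\eqref{eq:equivalence} gives the first bound in~\eqref{eq:plus}. If we choose $y'\in w^{-1}K^-$, then $\norm{u}_{w^{-1}K^-}\ll D(wx,wx')$, and the second bound follows as well.

Finally, let $x$ be the attracting point of a letter $\g$ and let $x'\in K^+\setminus\{x\}$. Suppose that $D(x,x')=0$. Then $u\in\Ecal_0$, so $\g^{-n}\cdot u\in\Ecal_0$ and $u$ vanishes on $\g^nK^-$ for all $n\geq0$. Since $K^-$ contains a point other than the repelling point of $\g$, continuity gives $u(x)=0$. But $u(x)=-d(x',x)^\kappa/d(x',y')^\kappa\neq0$.
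\end{proof}

\subsection{Proof of Proposition~\ref{prop:uni}}
A word $w$ with $m$ letters has $|w|\geq m\log2$, and the sets $wK^+$ and $w^{-1}K^-$ have diameter at most $2^{-m}$. Moreover $\tau(w,x)=|w|+O(1)$ by~\eqref{eq:distortion}. Passing to a convolution power, we may thus assume that every letter satisfies $|\g|\geq1$ and $1\leq\tau(\g,\cdot)\leq2|\g|$, and that $\g K^+$ and $\g^{-1}K^-$ have diameter at most $\theta/C_1$.

By~\eqref{eq:plus}, $|[\g x,\g x';y,y']|=|[x,x';\g^{-1}y,\g^{-1}y']|\leq\theta D(x,x')$. This proves (1) and the bound $\ell(\g w)\leq\theta\ell(w)$. The rest of (2) follows from Lemma~\ref{lem:norms} and the formula $\ell(w\g)=\diam_{D^-}(\g^{-1}w^{-1}K^-)$.

For (3), use compactness to choose a finite set $\Fcal$ of letters such that every ball of radius $1/(8C_1)$ in $K^+$ contains some $aK^+$ with $a\in\Fcal$, and every such ball in $K^-$ contains some $c^{-1}K^-$ with $c\in\Fcal$. The function
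\[
(z_1,z_2,y_1,y_2)\longmapsto[wz_1,wz_2;y_1,y_2]=[z_1,z_2;w^{-1}y_1,w^{-1}y_2]
\]
on $(K^+)^2\times(K^-)^2$ has maximum modulus $\ell(w)$. By additivity, \eqref{eq:plus} and~\eqref{eq:minus}, it is $C_1\ell(w)$-Lipschitz in each variable. Choosing the four letters from the balls about a maximum point, we find that its modulus is at least $\ell(w)/2$ on $a_1K^+\times a_2K^+\times c_1^{-1}K^-\times c_2^{-1}K^-$. By~\eqref{eq:temporal}, the expression in (3) equals $|[x_1,x_2;c_1^{-1}y_0,c_2^{-1}y_0]|$. \qed

\section{The Dolgopyat Estimate}\label{sec:dolgopyat}

From now on $p$ is as in Proposition~\ref{prop:uni}. Let $\Bcal$ be the Banach space of $D$-Lipschitz functions $\phi\colon K^+\to\mathbb C$, with norm $\norm{\phi}=\sup|\phi|+\Lip_D\phi$. The transfer operators are
\[
P_s\phi(x)=\sum_\g p_\g\,e^{-s\tau(\g,x)}\phi(\g x).
\]
By~\eqref{eq:temporal} and Proposition~\ref{prop:uni}(1), every word $w$ satisfies
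\begin{equation}\label{eq:wordbound}
\norm{e^{-s\tau(w,\cdot)}\,\phi\circ w}\ll(1+|s|)\,\norm{\phi}\,\sup_{K^+}e^{-\Re(s)\tau(w,\cdot)}.
\end{equation}
So $P_s$ is a holomorphic family of operators on $\Bcal$ for $\Re s>-\e_0/2$. In that half plane, $\norm{P_s^n}\ll(1+|s|)\Theta^n$ with $\Theta=\sum_\g p_\g e^{\e_0|\g|}$. For $\Re s\geq0$ we have $\norm{P_s^n}\ll(1+|s|)e^{-n\Re s}$. The goal of this section is the following estimate on the imaginary axis.

\begin{thm}\label{thm:dolgopyat}
For every $b_0>0$ there is $\e_1>0$ such that for all $|b|\geq b_0$, $n\geq0$ and $\phi\in\Bcal$,
\[
\norm{P_{ib}^n\phi}_{L^2(\nu)}\ll_{b_0}(1+|b|)\,e^{-\e_1n}\norm{\phi}.
\]
\end{thm}

\subsection{Sketch of the proof}
If $\ell(w)$ is comparable to $1/|b|$, non-integrability forces $P_{ib}$ to gain a constant factor on at least one subcylinder $waK^+$. We slide a window of this size along the random sequence $\g_1,\g_2,\dots$, advancing its left end by one letter for each application of $P_{ib}$. The letter just beyond the right end is independent of what came before, so it equals the favorable letter $a$ with probability bounded below. The only obstacle is that a long letter can hold up the right end of the window, and this is controlled by the exponential moment.

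\subsection{Cancellation in one step}
Fix $b\neq0$ and write $P=P_{ib}$. Let $p_*=\min_{a\in\Fcal}p_a$. For a word $w$, put
\[
N_w(\phi)=\max\Big\{\sup_{wK^+}|\phi|,\ \frac1{2|b|}\Lip_D\big(\phi|_{wK^+}\big)\Big\}.
\]
This quantity can only decrease when letters are appended to $w$.

\begin{lem}\label{lem:step}
For every word $w$ and $\phi\in\Bcal$, we have $N_w(P\phi)^2\leq\sum_\g p_\g N_{\g w}(\phi)^2$. If $\lambda:=|b|\ell(w)\leq1$, then there is $a\in\Fcal$ such that
\[
N_{wa}(P\phi)^2\leq\big(1-10^{-4}p_*\lambda^2\big)\sum_\g p_\g N_{\g w}(\phi)^2 .
\]
\end{lem}

\begin{proof}
Let $M_\g=N_{\g w}(\phi)$. We may normalize so that $\sum_\g p_\g M_\g^2=1$. Put $Z_\g(x)=e^{-ib\tau(\g,x)}\phi(\g x)$. On $wK^+$ we have $|Z_\g|\leq M_\g$ and $\Lip_DZ_\g\leq(1+2\theta)|b|M_\g$. By Cauchy--Schwarz, $|P\phi|\leq1$ and $\Lip_D(P\phi)/(2|b|)\leq0.51$ on $wK^+$. This proves the first assertion, and for the second it remains to improve the bound on $|P\phi|$.

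Take $a_1,a_2,c_1,c_2$ from Proposition~\ref{prop:uni}(3) and put $\zeta=\lambda/100>0$. If neither $a_1$ nor $a_2$ works, there are points $x_i\in wa_iK^+$ with $|P\phi(x_i)|^2>1-p_*\zeta^2$ for $i=1,2$. In the identity
\[
\sum_\g p_\g\Big(M_\g^2-|Z_\g(x_i)|^2+|Z_\g(x_i)-P\phi(x_i)|^2\Big)=1-|P\phi(x_i)|^2
\]
all terms are non-negative. Hence, for $c\in\{c_1,c_2\}$,
\[
|Z_c(x_i)-P\phi(x_i)|\leq\zeta,\qquad M_c^2\leq(1+\zeta)^2+\zeta^2\leq4 .
\]
Let $\alpha_c=e^{-ib(\tau(c,x_1)-\tau(c,x_2))}$. Then
\[
|Z_c(x_1)-\alpha_cZ_c(x_2)|=|\phi(cx_1)-\phi(cx_2)|\leq2|b|M_c\,\theta\ell(w)\leq4\zeta,
\]
and so $|P\phi(x_1)-\alpha_cP\phi(x_2)|\leq6\zeta$. Comparing $c_1$ with $c_2$ gives
\[
|\alpha_{c_1}-\alpha_{c_2}|\,|P\phi(x_2)|\leq12\zeta<\lambda/8 .
\]
On the other hand, by Proposition~\ref{prop:uni}(3), the angle between $\alpha_{c_1}$ and $\alpha_{c_2}$ lies in $[\lambda/2,\lambda]\subseteq[0,1]$. Thus $|\alpha_{c_1}-\alpha_{c_2}|\geq\lambda/4$. Since $|P\phi(x_2)|\geq1/2$, this is a contradiction.
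\end{proof}

\subsection{Proof of Theorem~\ref{thm:dolgopyat}}
Let $\lambda_0=\min\{1,b_0\ell(e)/2\}$. By the exponential moment, we can fix $A\geq1$ so large that the independent variables $Y_j=|\g_j|\,\mathbf 1_{\{|\g_j|>A\}}$ satisfy
\begin{equation}\label{eq:A}
C_2\,\E\big[Y_je^{\e_0Y_j/2}\big]\leq1/2 .
\end{equation}
Put $\eta=10^{-4}p_*\lambda_0^2e^{-2C_2A}$ and $q=1-p_*\eta$. None of these constants depends on $b$.

\subsubsection*{The sliding window}
For $k\geq1$, let $j(k)$ be the least $j\geq k$ with $|b|\ell(\g_k\cdots\g_j)\leq\lambda_0$, and let $W_k=\g_k\cdots\g_{j(k)}$. Both depend only on $\g_k,\g_{k+1},\dots$. Proposition~\ref{prop:uni}(2) gives
\[
j(k)\leq j(k+1),\qquad j(k)\leq k+J,
\]
for a deterministic integer $J\leq\log(1+|b|)+O_{b_0}(1)$.

We call $k$ \emph{active} if $j(k+1)>j(k)$ and $|\g_{j(k)}|\leq A$. In that case the minimality of $j(k)$, together with $|b|\ell(e)>\lambda_0$, gives
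\begin{equation}\label{eq:window}
\lambda_0e^{-C_2A}\leq|b|\ell(W_k)\leq\lambda_0 .
\end{equation}

Write $\phi_k=P^k\phi$. For each $k\geq1$ and each word $w$ with $|b|\ell(w)\leq1$, fix a letter $a_k(w)\in\Fcal$ given by Lemma~\ref{lem:step} for $\phi_{k-1}$. Define
\[
\chi_k=\begin{cases}1-\eta&\text{if $k$ is active and }\g_{j(k)+1}=a_k(W_k),\\ 1&\text{otherwise},\end{cases}
\qquad X_k=N_{\g_kW_{k+1}}(\phi_k)^2,
\]
the latter also for $k=0$. For $k\geq1$, the word $\g_kW_{k+1}$ begins with $W_k$, and it begins with $W_k\g_{j(k)+1}$ if $k$ is active. So Lemma~\ref{lem:step}, \eqref{eq:window} and the independence of the letters give
\[
X_k\leq\chi_k\sum_\g p_\g N_{\g W_k}(\phi_{k-1})^2=\chi_k\,\E\big[X_{k-1}\mid\g_k,\g_{k+1},\dots\big].
\]
Since $\chi_k$ is a function of $\g_k,\g_{k+1},\dots$, induction yields
\[
X_n\leq N_e(\phi)^2\,\E\big[\chi_1\cdots\chi_n\mid\g_n,\g_{n+1},\dots\big].
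\]
The point $x(T^{n-1}\w)$ has law $\nu$ and lies in $\g_nW_{n+1}K^+$. Therefore
\begin{equation}\label{eq:product}
\norm{\phi_n}_{L^2(\nu)}^2\leq\E X_n\ll_{b_0}\norm{\phi}^2\,\E[\chi_1\cdots\chi_n].
\end{equation}

\subsubsection*{Collecting the gains}
Let $\Ncal$ be the number of active $k\in[1,n]$. For each $j$ there is at most one active $k\leq n$ with $j(k)=j$. Whether there is one, and if so the values of $k$ and $W_k$, are determined by $\g_1,\dots,\g_j$. Given these letters, the next letter $\g_{j+1}$ equals $a_k(W_k)$ with probability at least $p_*$, so the conditional expectation of $\chi_k$ is at most $q$. Revealing the letters one at a time, we obtain
\[
\E\big[q^{-\Ncal}\chi_1\cdots\chi_n\big]\leq1 .
\]
Since $\chi_k^2\leq\chi_k$, Cauchy--Schwarz gives
\begin{equation}\label{eq:martingale}
\big(\E[\chi_1\cdots\chi_n]\big)^2\leq\E\,q^{\Ncal}.
\end{equation}

\subsubsection*{Counting active indices}
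Suppose that $k<k'$ and $j(k)=j(k')=j$. By Proposition~\ref{prop:uni}(2),
\[
\lambda_0<|b|\ell(\g_k\cdots\g_{j-1})\leq\theta^{k'-k}e^{C_2|\g_j|}\,|b|\ell(\g_{k'}\cdots\g_j)\leq\theta^{k'-k}e^{C_2|\g_j|}\lambda_0 .
\]
So $k'-k\leq C_2|\g_j|/4$, and the interval $\{k:j(k)=j\}$ has at most $C_2|\g_j|$ elements. These intervals, for $j\leq n+J$, cover $[1,n]$. If such an interval is non-empty and $|\g_j|\leq A$, its largest element is active. At most one of the intervals meeting $[1,n]$ has its largest element beyond $n$. Hence
\[
n\leq C_2A(\Ncal+1)+C_2\sum_{j=1}^{n+J}Y_j .
\]
Fix $t\in(0,1]$ with $tC_2A\leq\log(1/q)$ and $tC_2\leq\e_0/2$. The inequality $e^u\leq1+ue^u$ and~\eqref{eq:A} give $\E e^{tC_2Y_j}\leq e^{t/2}$. Thus
\[
\E\,q^{\Ncal}\leq\E\,e^{-tC_2A\Ncal}\leq q^{-1}e^{-tn}e^{t(n+J)/2}\ll_{b_0}(1+|b|)\,e^{-tn/2}.
\]
Together with~\eqref{eq:product} and~\eqref{eq:martingale}, this proves the theorem with $\e_1=t/8$. \qed

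\subsection{Continuation of the resolvent}
For $\Re s>0$, regard $\Rcal(s)=\sum_{n\geq0}P_s^n$ as an operator from $\Bcal$ to $L^2(\nu)$.

\begin{cor}\label{cor:resolvent}
For all small enough $\e>0$, the family $\Rcal(s)$ extends meromorphically to the strip $|\Re s|<\e$, with no pole other than $0$. At points of this strip with $|s|\geq\e/2$, we have $\norm{\Rcal(s)}\ll_\e1+|s|$.
\end{cor}

\begin{proof}
The operator $P_0$ preserves $\nu$-integrals and contracts $\Lip_D$ by the factor $\theta$. It is therefore the sum of the rank one projection $\phi\mapsto\int\phi\,d\nu$ and an operator of spectral radius at most $\theta$. Also, $1-P_s$ is invertible for $\Re s>0$. By the analytic Fredholm theorem, there is $b_0\in(0,\e_0/8)$ such that $(1-P_s)^{-1}$ is meromorphic on $|s|<4b_0$, with no pole other than $0$.

Now let $|b|\geq2b_0$. On the disc $|s-ib|\leq b_0$, the function $\log\norm{P_s^n}_{\Bcal\to L^2(\nu)}$ is subharmonic and at most $\log(C(1+|b|))+n\log\Theta$. On the vertical diameter it is at most $\log(C(1+|b|))-\e_1n$, by Theorem~\ref{thm:dolgopyat}. In each half disc, the harmonic measure of the semicircle tends to $0$ as we approach the center. The two-constants theorem therefore gives $\e\in(0,b_0)$, independent of $b$ and $n$, such that
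\[
\norm{P_{a+ib}^n}_{\Bcal\to L^2(\nu)}\ll(1+|b|)\,e^{-\e_1n/2}\qquad(|a|\leq\e,\ |b|\geq2b_0).
\]
So the series defining $\Rcal(s)$ converges in this region and satisfies the stated bound. It agrees with $(1-P_s)^{-1}$ where both are defined, and the two regions cover the strip.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

It remains to relate the random walk to the geodesic flow and to express the Laplace transform of a correlation function through $\Rcal(s)$.

\subsection{The suspension}
For $y\in K^-$, $x\in K^+$ and $u\in\R$, let $v(y,x,u)$ be the unit vector tangent to the geodesic from $y$ to $x$ at the point $z$ with $\beta_x(o,z)=u-2\log d(x,y_0)$. The geodesic flow translates $u$. For a letter $\g$, the definition of $\tau$ gives
\[
\g\,v(\g^{-1}y,x,u)=v\big(y,\g x,u+\tau(\g,x)\big).
\]
Define
\[
\Pi(\w,u)=\G\,v(y(\w),x(\w),u)\in\Xcal,\qquad r_n(\w)=\tau\big(\g_1\cdots\g_n,x(T^n\w)\big),\qquad r=r_1 .
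\]
Then $r_n=\sum_{i<n}r\circ T^i$ and $1\leq r\leq2|\g_1|$. Since $x(\w)=\g_1x(T\w)$ and $y(T\w)=\g_1^{-1}y(\w)$, we have
\begin{equation}\label{eq:factor}
g_t\Pi(\w,u)=\Pi(\w,u+t),\qquad\Pi(\w,u+r_n(\w))=\Pi(T^n\w,u).
\end{equation}

\begin{lem}\label{lem:bms}
For every bounded Borel function $f$ on $\Xcal$,
\[
\int_\Xcal f\,d\bms=\frac1{\E r}\,\E\int_0^{r(\w)}f(\Pi(\w,u))\,du .
\]
\end{lem}

\begin{proof}
The right side defines a probability measure $m$ on $\Xcal$. It is $g_t$-invariant, since by~\eqref{eq:factor} it is the image of the invariant measure of the suspension flow over $T$ with roof $r$. It suffices to compare $m$ and $\bms$ on bounded Lipschitz functions $f$.

For such $f$, the limit of the forward time averages along a geodesic depends only on its forward endpoint. By (G4), the ergodic theorem and Fubini's theorem, this limit exists and equals $\int f\,d\bms$ for $\mu$-almost every endpoint. The law $\nu$ of $x(\w)$ is absolutely continuous with respect to $\mu$, so the time averages converge to $\int f\,d\bms$ at $m$-almost every point. Integrating against the invariant measure $m$ gives $\int f\,dm=\int f\,d\bms$.
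\end{proof}

\subsection{The Laplace transform}
We may assume that $\int f\,d\bms=0$ and $\norm{f}_{\Lip},\norm{g}_{\Lip}\leq1$. All implicit constants below are independent of $f$ and $g$. For $t\geq0$ and $\Re s>0$, let
\[
\Ccal(t)=\int_\Xcal f\circ g_t\cdot g\,d\bms,\qquad\hat\Ccal(s)=\int_0^\infty e^{-st}\Ccal(t)\,dt .
\]

\begin{prop}\label{prop:laplace}
There is $\e>0$, depending only on $\G$, such that $\hat\Ccal$ extends holomorphically to the strip $|\Re s|<\e$. At points of this strip with $|s|\geq\e/2$, we have $\hat\Ccal(s)\ll(1+|s|)^2$.
\end{prop}

\begin{proof}
Put
\[
F_s(\w)=\int_0^{r(\w)}e^{-su}f(\Pi(\w,u))\,du,\qquad G_s(\w)=\int_0^{r(\w)}e^{su}g(\Pi(\w,u))\,du .
\]
Apply Lemma~\ref{lem:bms} to $f\circ g_t\cdot g$, and cut the forward orbit at the times $r_n$ using~\eqref{eq:factor}. For small $\Re s>0$ this gives
\begin{equation}\label{eq:series}
(\E r)\,\hat\Ccal(s)=H(s)+\sum_{n\geq1}\E\big[G_s\cdot F_s\circ T^n\cdot e^{-sr_n}\big],
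\end{equation}
where
\[
H(s)=\E\int_0^r\!\!\int_u^re^{s(u-u')}g(\Pi(\w,u))\,f(\Pi(\w,u'))\,du'\,du
\]
is holomorphic and bounded for $\Re s>-\e_0/4$.

\smallskip
\emph{Approximation by functions of finitely many letters.}
Let $\alpha=\e_0/28$ and $|\Re s|\leq\alpha$. Suppose that $\w$ and $\w'$ have the same letters in the positions $-k<i\leq k$, where $k\geq1$. Then $d(x(\w),x(\w'))$, $d(y(\w),y(\w'))$ and $|r(\w)-r(\w')|$ are all $\ll2^{-k}$.

The map $(y,x)\mapsto v(y,x,0)$ is Lipschitz on $K^-\times K^+$. Indeed, Hopf coordinates are smooth, the angle at $o$ between two boundary points is $\ll$ their visual distance, and $\log d(\cdot,y_0)$ is Lipschitz on $K^+$. Moreover $g_u$ has Lipschitz constant $\ll e^{2u}$ for $u\geq0$. Hence, for $u\geq0$,
\[
|f(\Pi(\w,u))-f(\Pi(\w',u))|\ll\min\{1,e^{2u}2^{-k}\}\leq e^{2\alpha u}2^{-\alpha k}.
\]
It follows that $F_s(\w)\ll e^{7\alpha|\g_1|}$ and $F_s(\w)-F_s(\w')\ll e^{7\alpha|\g_1|}2^{-\alpha k}$, and likewise for $G_s$. The function $e^{7\alpha|\g_1|}$ is in $L^4$. Taking successive differences of conditional expectations, we can thus write
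\[
F_s=\sum_{k\geq1}F_s^k,\qquad G_s=\sum_{k\geq1}G_s^k,\qquad\norm{F_s^k}_{L^4}+\norm{G_s^k}_{L^4}\ll2^{-\alpha k},
\]
where $F_s^k$ and $G_s^k$ are holomorphic in $s$ and depend only on the letters $\g_i$ with $-k<i\leq k$.

Fix $\e\in(0,\alpha)$ small enough for Corollary~\ref{cor:resolvent} and such that
\begin{equation}\label{eq:epsilon}
\big\lVert e^{2\e(|\g_1|+\dots+|\g_n|)}\big\rVert_{L^4}\leq2^{\alpha n/2}\qquad(n\geq1).
\end{equation}
For $0<\Re s<\e$, the series in~\eqref{eq:series} equals $\sum_{j,k,n\geq1}S^{j,k}_n(s)$, where
\[
S_n^{j,k}(s)=\E\big[G_s^j\cdot F_s^k\circ T^n\cdot e^{-sr_n}\big].
\]
The triple series converges absolutely because $r_n\geq n$.

\smallskip
\emph{Summation over $n$.}
Let $|\Re s|<\e$. If $n<j+k$, H\"older's inequality and~\eqref{eq:epsilon} give $S_n^{j,k}(s)\ll2^{-\alpha(j+k)/2}$. So the terms with $n<j+k$ add up to a bounded holomorphic function on the strip. For the other terms, put
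\[
\phi_s^j(x)=\E\big[G_s^j\,e^{-s\tau(\g_1\cdots\g_j,x)}\big],\qquad\Psi_s^k=F_s^k\circ T^k\cdot e^{-sr_k}.
\]
By~\eqref{eq:wordbound} and~\eqref{eq:epsilon}, these are holomorphic in $s$ with values in $\Bcal$ and $L^2$ respectively, and
\[
\norm{\phi_s^j}\ll(1+|s|)\,2^{-\alpha j/2},\qquad\norm{\Psi_s^k}_{L^2}\ll2^{-\alpha k/2}.
\]
Let $n\geq j+k$ and $m=n-k$. By the cocycle identity,
\[
F_s^k\circ T^n\cdot e^{-sr_n}=e^{-s\tau(\g_1\cdots\g_m,\,x(T^m\w))}\cdot\Psi_s^k\circ T^m .
\]
Both $x(T^m\w)$ and $\Psi_s^k\circ T^m$ depend only on the letters $\g_i$ with $i>m$, while $G_s^j$ depends only on those with $i\leq j$. Integrating first over the letters with $i\leq j$, then over those with $j<i\leq m$, and using shift invariance, we get
\[
S_n^{j,k}(s)=\E\big[(P_s^{\,n-j-k}\phi_s^j)(x(\w))\,\Psi_s^k(\w)\big].
\]
Hence, for $0<\Re s<\e$, the terms with $n\geq j+k$ add up to
\[
\sum_{j,k\geq1}\E\big[(\Rcal(s)\phi_s^j)(x(\w))\,\Psi_s^k(\w)\big].
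\]
Since $x(\w)$ has law $\nu$, the $(j,k)$ term is $\ll\norm{\Rcal(s)}(1+|s|)\,2^{-\alpha(j+k)/2}$. By Corollary~\ref{cor:resolvent}, $\hat\Ccal$ extends meromorphically to the strip, satisfies the stated bound, and has no pole other than possibly $0$.

Finally, the Ces\`aro averages of $\Ccal$ tend to $0$ by ergodicity. So $s\hat\Ccal(s)\to0$ as $s\downarrow0$, and $0$ is not a pole.
\end{proof}

\subsection{Conclusion of the proof}
Extend $\Ccal$ by zero to negative times. Let $\psi\geq0$ be a smooth function with integral one and compact support in $(0,1)$. For $0<h\leq1$, put $\Ccal_h(t)=\int\Ccal(t-hu)\psi(u)\,du$. Since $f$ is Lipschitz, $\Ccal(t)-\Ccal_h(t)\ll h$ for $t\geq1$.

The Laplace transform of $\Ccal_h$ is $\hat\Ccal(s)\hat\psi(hs)$, and $\hat\psi(hs)\ll(1+h|s|)^{-4}$ for $|\Re s|<\e$. By Proposition~\ref{prop:laplace}, we may move the inversion integral from the line $\Re s=\e/2$ to the line $\Re s=-\e/2$. This gives
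\[
\Ccal_h(t)=\frac1{2\pi i}\int_{\Re s=-\e/2}e^{st}\,\hat\Ccal(s)\,\hat\psi(hs)\,ds
\ll e^{-\e t/2}\int_\R\frac{(1+|b|)^2}{(1+h|b|)^4}\,db\ll h^{-3}e^{-\e t/2}.
\]
Taking $h=e^{-\e t/8}$, we obtain $\Ccal(t)\ll e^{-\e t/8}$ for $t\geq1$. The same bound is trivial for $0\leq t\leq1$. This proves Theorem~\ref{thm:main} with $\sigma_0=\e/8$. \qed

\end{document}
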